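\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{propA}{Proposition A}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}

\newcommand{\diam}{\operatorname{diam}}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cO{\mathcal O}
\def\sB{\mathsf B}
\def\sJ{\mathsf J}
\def\sV{\mathsf V}
\def\sX{\mathsf X}
\def\pp{{\mathbb P}(\C_p)}

\begin{document}
\title{Structural stability of $p$-adic rational maps.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ma\~n\'e, Sad and Sullivan, and independently Lyubich, proved that stable parameters are dense in every holomorphic family of complex rational maps.
We prove this over $\C_p$, with no restriction on the prime or on the ramification.
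The conjugacies we obtain are isometries.
We also answer two problems of Rivera-Letelier: a parameter with an active critical point is accumulated by Misiurewicz bifurcations, and we characterize the algebraic families having such a bifurcation.
When $p$ exceeds the degree, every bifurcation comes from an active critical point.
In general this is false: for every $p$ there is an unstable polynomial all of whose critical points escape to infinity.
\end{abstract}
\maketitle

\section{Introduction.}
Throughout the paper $p$ is a prime, and rational maps have coefficients in $\C_p$ and degree $d \ge 2$.
A {\it family} is a collection of rational maps $R_t$ of constant degree whose coefficients are holomorphic functions of a parameter $t$ in a closed polydisk.
We study how the dynamics of $R_t$ on its Julia set depends on $t$.

\subsection{Structural stability.}
Let $\sJ(R)$ be the Julia set of $R$ in the Berkovich projective line, and let $J(R) = \sJ(R) \cap \pp$.
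Two rational maps $R$ and $\widetilde R$ are {\it $J$-equivalent} if they are conjugate by a homeomorphism $\sJ(R) \to \sJ(\widetilde R)$ that preserves local degrees and maps $J(R)$ onto $J(\widetilde R)$.
The equivalence is {\it isometric} if it preserves the chordal distance on $J(R)$ and the hyperbolic distance on $\sJ(R) \setminus J(R)$.
A parameter $t_0$ of a family is {\it stable} if $R_t$ is $J$-equivalent to $R_{t_0}$ for all $t$ near $t_0$.
The remaining parameters form the {\it bifurcation locus}.

The density of stability is the basic theorem of the bifurcation theory of complex rational maps~\cite{MSS},~\cite{Ly}.
Our main result is its $p$-adic counterpart.

\begin{thmA}
In every family of rational maps the stable parameters form an open and dense set.
In fact, there is an open and dense set of parameters $t_0$ such that $R_t$ is isometrically $J$-equivalent to $R_{t_0}$ for every $t$ near $t_0$.
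\end{thmA}

In particular this applies to the space of all rational maps of degree $d$, and to that of all polynomials.
The conjugacy also preserves the equilibrium measure.
So the topological entropy on $\sJ(R)$ and the entropy of this measure are locally constant on an open and dense set.

The closest earlier results are those of Lee~\cite{Le}, for expanding maps, and of Benedetto and Lee~\cite{BL}.
The latter construct isometric conjugacies when the spherical derivatives of the iterates are bounded from below on $\sJ(R)$, a hypothesis that excludes critical points in $J(R)$.
For Berkovich parameter spaces, T.~Silverman proved a $\lambda$-lemma~\cite{Si}, Irokawa studied activity measures~\cite{Ir}, and Roy studied the continuity of Julia sets~\cite{Ro}.
To our knowledge the density of stability was open, even for $p > d$.

\subsection{Active critical points.}
A {\it marked point} is a holomorphic function $a$ of the parameter with values in $\pp$.
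It is {\it passive} at $t_0$ if the functions $t \mapsto R_t^n(a(t))$ are equicontinuous on a neighborhood of $t_0$, and {\it active} otherwise.
At a {\it Misiurewicz bifurcation} a critical point lands on a repelling cycle, and ceases to do so for nearby parameters; the full definition is in Section~\ref{Misiurewicz}.

Rivera-Letelier used these bifurcations to produce wild recurrent critical points~\cite{Ri}.
In the same paper he proposed the set of parameters with an active critical point as the bifurcation locus, and asked whether each such parameter is accumulated by Misiurewicz bifurcations (Problem~2).

\begin{thmB}
Consider a one parameter family of rational maps.
\begin{enumerate}
\item[1.]
If a marked critical point is active at $t_0$, then $t_0$ is accumulated by Misiurewicz bifurcations, and it is not stable.
\item[2.]
Suppose that $p > d$ and that all the critical points are marked.
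Then the bifurcation locus, the set of parameters with an active critical point, and the closure of the set of Misiurewicz bifurcations coincide.
\end{enumerate}
\end{thmB}

The hypothesis $p > d$ cannot be dropped.
In contrast with the complex case, a map can be unstable while all of its critical points are attracted to a fixed point.

\begin{thmC}
For every $p$ there is a one parameter family of polynomials $R_t$ whose critical points escape to infinity for every $t$, and a convergent sequence of parameters $t_k \to t_*$, such that no $R_{t_k}|_{\sJ(R_{t_k})}$ is topologically conjugate to $R_{t_*}|_{\sJ(R_{t_*})}$.
\end{thmC}

\subsection{Algebraic families.}
An {\it algebraic family} is a morphism from an irreducible quasi-projective variety $X$ to the space of rational maps of degree $d$.
It has a Misiurewicz bifurcation if its pull-back by some holomorphic map from a ball to $X$ has one.
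Over $\C$, McMullen showed that this is the case for every non-trivial algebraic family not made of Latt\`es maps~\cite{Mc1},~\cite{Mc2}.
Rivera-Letelier observed that over $\C_p$ the family $z^2 + c$ is an exception, and asked for a characterization (\cite{Ri}, Problem~1).

When $X$ is a curve, let $\sX_{\rm rep}$ be the open set of those points of its Berkovich analytification for which some multiplier of a cycle has norm greater than~$1$.
Let $L$ be the function on the analytification given by the Lyapunov exponent of the equilibrium measure.

\begin{thmD}
Consider an algebraic family parameterized by $X$.
\begin{enumerate}
\item[1.]
If its image in moduli space has dimension at least~$2$, then it has a Misiurewicz bifurcation.
\item[2.]
If $X$ is a smooth curve, then it has a Misiurewicz bifurcation if and only if $L$ is not harmonic on $\sX_{\rm rep}$.
\end{enumerate}
\end{thmD}

For $z^2 + c$ we have $L = \log |2| + \frac12 \log^+ |c|$, which is harmonic on $\sX_{\rm rep} = \{ |4c| > 1 \}$.

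\subsection{Remarks.}
The complex proof moves the Julia set holomorphically.
This relies on the fact that unramified covers of a disk are trivial, which fails over $\C_p$ for covers of degree at least $p$.
We build the conjugacy one preimage at a time instead, by counting solutions in balls.
These counts depend only on the distances to finitely many points, in the spirit of Temkin's theorem on radial morphisms~\cite{Te}.
These points include more than the critical points, and Theorem~C shows that they must.

We do not claim that the conjugacies of Theorem~A depend continuously on the parameter.
Nor do we decide whether the rational maps with no critical point in $J(R)$ are dense.

Stable parameters need not be dense in $\Q_p$.
For $t \in \Z_p$, the polynomial $p^{-1}(z^p - z)(1 - p^2 z)^2 + t$ maps $\Z_p$ to itself, with derivative of norm $|p|^{-1}$, and it maps the critical point $p^{-2}$ to $t$.
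So the derivative in $t$ of the $n$-th image of $t$ has norm $|p|^{-n}$.
This critical point is thus active at every $t \in \Z_p$.

\section{Preliminaries.}
We write $B(x, r)$ and $B^-(x, r)$ for the closed and the open ball of $\C_p$ with center $x$ and radius $r$, and $\cO_p = B(0, 1)$.
The corresponding Berkovich balls are $\sB(x, r)$ and $\sB^-(x, r)$, and $\zeta(x, r)$ is the point defined by $B(x, r)$.
The norm of a rational function $G$ at a Berkovich point $\xi$ is $|G|(\xi)$.
We abbreviate $|z - y|(\xi)$ to $|\xi - y|$.
Recall that
\begin{equation}\label{Cauchy}
|G'|(\xi) \cdot \diam(\xi) \le |G|(\xi).
\end{equation}

The support of the equilibrium measure $\mu_R$ is $\sJ(R)$.
If $b \in \pp$ has an infinite backward orbit, then its $n$-th preimages, counted with multiplicity, equidistribute to $\mu_R$~\cite{FR1}.
See~\cite{BR} and~\cite{Be3} for background.

\subsection{Steady functions.}\label{steady}
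Let $\phi$ be a holomorphic function on a closed polydisk $T$, and let $\| \phi \|$ be its supremum norm.
The set $\phi(T)$ is a point or a closed ball, as one sees by restricting to lines.
So there are two possibilities.
\begin{enumerate}
\item[1.]
$\phi$ has no zero, and $|\phi(t) - \phi(t')| < |\phi(t)|$ for all $t, t' \in T$.
Then $1/\phi$ is holomorphic.
\item[2.]
$\phi$ has a zero, and $\phi(T) = B(0, \| \phi \|)$.
\end{enumerate}
We call $\phi$ {\it steady} if $|\phi|$ is constant.
Equivalently, $\phi$ vanishes either nowhere or identically.

\subsection{Traps.}\label{traps}
Fix a family and a parameter $t_0$.
The map $R_{t_0}$ has a non-repelling fixed point~\cite{Be1}, which we move to $\infty$ by a M\"obius transformation preserving the chordal metric.
For a large $\varrho \in |\C_p^*|$ put
$$
D = B(0, \varrho)
\quad \mbox{and} \quad
W = \pp \setminus D.
$$
Then $R_{t_0}(W) \subset W$.
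Moreover $R_{t_0}(D)$ meets $W$, since either $D$ contains a pole or $R_{t_0}$ is a polynomial.
Both properties hold for $R_t$ when $t$ is in a small polydisk around $t_0$.
We call $W$ a {\it trap} over this polydisk, and we say that a point {\it escapes} if its orbit enters $W$.

\begin{lem}
A marked point $a$ is active at $t_0$ if and only if $a(t_0)$ does not escape, but $a(t)$ escapes for parameters $t$ arbitrarily close to $t_0$.
\end{lem}

\begin{proof}
If $a(t)$ escapes for no $t$ near $t_0$, the functions $R_t^n(a(t))$ are holomorphic and bounded by $\varrho$, hence uniformly Lipschitz.
If $a(t_0)$ escapes, the same argument applies for large $n$ in the coordinate $1/z$.
In the remaining case equicontinuity fails, because $D$ and $W$ are at positive chordal distance.
\end{proof}

\subsection{Misiurewicz bifurcations.}\label{Misiurewicz}
We use the definition of~\cite{Mc2} and~\cite{Ri}.
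Let $c$ be a critical point of a one parameter family, marked near $t_1$.
There is a {\it Misiurewicz bifurcation} at $t_1$ if, after replacing the family by an iterate, the following hold for some $\ell \ge 1$.
\begin{enumerate}
\item[(M1)]
$R_{t_1}^\ell(c(t_1))$ is a repelling fixed point.
\item[(M2)]
Infinitely many points are mapped to $c(t_1)$ with local degree~$1$ by an iterate of $R_{t_1}$.
\item[(M3)]
$R_t^\ell(c(t))$ is not identically a fixed point of $R_t$.
\item[(M4)]
The local degree of $R_t^\ell$ at $c(t)$ is constant near $t_1$.
\end{enumerate}

Conditions (M1) and (M3) alone imply that $c$ is active at $t_1$.
Indeed, let $w(t)$ be the continuation of the fixed point and $\lambda$ its multiplier at $t_1$.
Each iteration multiplies the leading Taylor coefficient of $R_t^n(c(t)) - w(t)$ at $t_1$ by $\lambda$.
So these functions are not uniformly bounded on any neighborhood of $t_1$.

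\subsection{Extension of isometries.}\label{extension}
The next lemma reduces the construction of a $J$-equivalence to a single backward orbit.

\begin{lem}
Let $f$ and $g$ be rational maps of degree $d$, and let $b \in \C_p$ be a non-periodic point of $f$ lying in no critical orbit of $f$.
Assume that
$$
E = \bigcup_{n \ge 0} f^{-n}(b)
\quad \mbox{and} \quad
E' = \bigcup_{n \ge 0} g^{-n}(b)
$$
are bounded subsets of $\C_p$.
Let $h : E \to E'$ fix $b$, preserve the distance $|x - y|$, and satisfy $h \circ f = g \circ h$ on $E \setminus \{ b \}$.

Then $h$ induces by continuity a $J$-equivalence between $f$ and $g$.
It preserves $|x - y|$ on $J(f)$ and the hyperbolic distance on $\sJ(f) \setminus J(f)$, and it maps $\mu_f$ to $\mu_g$.
\end{lem}

\begin{proof}
The set $f^{-n}(b)$ has $d^n$ elements, so $h$ maps it onto $g^{-n}(b)$.
Thus $h$ is a bijection.
Let $\overline E$ be the closure of $E$ in the Berkovich line.
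For $\xi \in \overline E$, $y \in \C_p$ and $\varepsilon > 0$, there is $x \in E$ with $|x - y| < |\xi - y| + \varepsilon$.
Together with the ultrametric inequality, this gives
$$
|\xi - y| = \inf_{x \in E} \max \{ |\xi - x|, |x - y| \}.
$$
So the continuous map $\xi \mapsto (|\xi - x|)_{x \in E}$ embeds the compact set $\overline E$ in $\R^E$.
Its image is the closure of the image of $E$, which depends only on the metric space $E$.
Hence $h$ extends to a homeomorphism $\overline E \to \overline{E'}$ with $|h(\xi) - h(x)| = |\xi - x|$ for $x \in E$.

For the same reason, when $\xi, \xi' \in \overline E$ the infimum
$$
\delta(\xi, \xi') = \inf_{y \in \C_p} \max \{ |\xi - y|, |\xi' - y| \}
$$
can be taken over $y \in E$.
So $h$ preserves $\delta$.
The points of $\C_p$ are those with $\delta(\xi, \xi) = 0$, and on them $\delta$ is the usual distance.
Between other points the hyperbolic distance is $\log \left( \delta(\xi, \xi')^2 / (\delta(\xi, \xi) \delta(\xi', \xi')) \right)$.

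By equidistribution $\mu_f$ is supported in the closure of $E \setminus \{ b \}$, and $h_* \mu_f = \mu_g$.
So $h(\sJ(f)) = \sJ(g)$, and $h \circ f = g \circ h$ on $\sJ(f)$ by continuity.
Finally let $\xi \in \sJ(f)$, and take a neighborhood $U$ of $\xi$ in $\overline E$ whose closure contains no other preimage of $f(\xi)$.
The local degree at $\xi$ is the number of preimages in $U$ of any point of $E$ close enough to $f(\xi)$.
So it is preserved by $h$.
\end{proof}

\section{Control sets.}
In this section we deduce Theorem~A from Proposition~A below, which is proved in Section~\ref{proof of A}.

Consider a family with a trap $W$ over a closed polydisk $T$.
Write $R_t(z) = P(t, z)/Q(t, z)$, where $P$ and $Q$ are polynomials in $z$ with holomorphic coefficients, coprime for each $t$.
Let $P_j(t, z)$ and $Q_j(t, z)$ be the coefficients of $u^j$ in $P(t, z + u)$ and $Q(t, z + u)$, and put $H_j = P_j Q - P Q_j$.
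Then
\begin{equation}\label{difference}
R_t(z + u) - R_t(z)
=
\frac{\sum_{j = 1}^d H_j(t, z) u^j}{Q(t, z) Q(t, z + u)}.
\end{equation}

Let $A$ be a finite set of holomorphic functions $T \to \C_p$.
We say that $A$ {\it splits} a polynomial if the polynomial has the form $e(t) \prod_i (z - a_i(t))$, with $e$ steady and $a_i \in A$.
We call $A$ a {\it control set} if it has the following four properties.
\begin{enumerate}
\item[(C1)]
$0 \in A$, and the difference of any two elements of $A$ is steady.
\item[(C2)]
$A$ splits $P$, $Q$ and $H_1, \ldots, H_d$.
For each root $a \in A$ of $Q$ and each $0 \le j \le d$, it also splits $P_j(t, a(t)) - z Q_j(t, a(t))$.
\item[(C3)]
For $a \in A$ and $n \ge 0$, the function $t \mapsto R_t^n(a(t))$ takes all its values in $D$ or all its values in $W$.
\end{enumerate}
Let $S$ be the set of the functions in (C3) with values in $D$.
They are holomorphic, and each of them escapes either for all $t$ or for no $t$.
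Those that escape form a finite set $S_0$.
\begin{enumerate}
\item[(C4)]
The difference of any two elements of $S_0$ is steady.
\end{enumerate}
These properties persist when $T$ is replaced by a smaller polydisk.

\begin{propA}
Suppose there is a control set on $T$, and let $t_0 \in T$.
Then $R_t$ is isometrically $J$-equivalent to $R_{t_0}$ for every $t$ near $t_0$.
\end{propA}

\subsection*{Proof of Theorem~A}
Both sets in the statement are open by definition.
By the proposition, it suffices to find a polydisk with a control set inside any given polydisk.
We may start with one over which there is a trap.

A non-zero polynomial with holomorphic coefficients is the product of its leading coefficient and of monic separable polynomials with meromorphic coefficients.
Choose a parameter at which the leading coefficient, the denominators and the discriminants do not vanish.
Near it the roots are holomorphic, by the implicit function theorem.
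We apply this first to $Q$ and then to the other polynomials in (C2).
Let $A$ consist of $0$ and all the roots obtained.

Next consider each $a \in A$ in turn.
If $a(t)$ escapes for no $t$, then (C3) holds for $a$.
Otherwise (C3) holds for $a$ near any parameter at which it escapes, since $D$ and $W$ are both open, and we pass to such a neighborhood.
Lastly, (C1) and (C4) concern finitely many holomorphic functions, so they hold on a smaller polydisk.
\qed

\section{Proof of Proposition~A.}\label{proof of A}
We construct an isometry between backward orbits that preserves the distances to all the points marked by $S$.
The base point is chosen in part~A.
The infinitely many elements of $S$ may cross each other; in part~B we show that this happens away from the backward orbit.
In part~C we count preimages in balls, and in part~D we construct the isometry.

\medskip
\noindent
{\bf A.}
Put $f = R_{t_0}$.
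The set $D \cap f^{-1}(W)$ is open and non-empty, so it contains a point $b$ outside the countable set $\{ s(t_0) \mid s \in S \}$.
Shrink $T$ around $t_0$ so that $R_t(b) \in W$ for all $t$, and so that $b - s$ has no zero for $s \in S_0$.
For the other $s \in S$ the function $b - s$ has no zero either, because $s(t)$ never escapes.
Thus $b - s$ is steady for every $s \in S$.

The point $b$ is not periodic.
It lies in no critical orbit of $f$, since the finite critical points are roots of $H_1$.
Fix $t_1 \in T$ and put $g = R_{t_1}$.
The backward orbits $E$ and $E'$ of $b$ under $f$ and $g$ are contained in $D$, and all their points escape.

\medskip
\noindent
{\bf B.}
Say that $s, \hat s \in S$ {\it collide} if $\hat s - s$ is not steady.
In that case we call $B(s(t), \| \hat s - s \|)$ a {\it collision ball} of $R_t$.
We prove that {\it no point of a collision ball escapes}.
As these balls are contained in $D$, it is enough to show that $R_t$ maps each of them into another one.

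We may assume that $s - a$ is steady for every $a \in A$.
Indeed, if $s - a$ is not steady, then $a \in S$ and $a$ collides with $s$.
If $\| s - a \| \ge \| \hat s - s \|$, replace $(s, \hat s)$ by $(a, s)$.
Otherwise $\| \hat s - a \| = \| \hat s - s \|$, while $|\hat s - a|$ is smaller at a zero of $\hat s - s$.
So $a$ collides with $\hat s$, and we replace $(s, \hat s)$ by $(a, \hat s)$.
In both cases the new collision ball contains the old one, and (C1) gives the assumption.

By (C2), the functions $Q(t, s(t))$ and $H_j(t, s(t))$ are now steady.
Since $s$ and $\hat s$ agree at some parameter, both or neither belong to $S_0$.
By (C4) neither does.
So $s_+(t) = R_t(s(t))$ and $\hat s_+(t) = R_t(\hat s(t))$ belong to $S$.
Put $\phi = \hat s - s$ and $\sigma = \| \phi \|$, so that $\phi(T) = B(0, \sigma)$.

The ball $B(s(t), \sigma)$ contains no pole.
Otherwise there is a root $a \in A$ of $Q$ for which the constant $|a - s|$ belongs to $(0, \sigma]$.
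At a parameter where $\phi$ takes the value $a(t_0) - s(t_0)$ we have $|\hat s - a| < |a - s|$, by Section~\ref{steady}.
At a zero of $\phi$ we have equality.
So $\hat s - a$ is not steady and has a zero.
This is impossible, as $\hat s$ never escapes.

By~\eqref{difference} it follows that $R_t$ maps $B(s(t), \sigma)$ into $B(s_+(t), \sigma_+)$, where
$$
\sigma_+ = |Q(t, s(t))|^{-2} \max_{1 \le j \le d} |H_j(t, s(t))| \sigma^j > 0
$$
is independent of $t$.
Choose $u \in B(0, \sigma)$ at which $\sum_j H_j(t_0, s(t_0)) u^j$ has maximal norm, and then $t$ with $\phi(t) = u$.
Replacing $t_0$ by $t$ changes each non-zero coefficient of this polynomial by less than its norm.
Hence $|\hat s_+(t) - s_+(t)| = \sigma_+$.
On the other hand $\hat s_+ - s_+$ vanishes where $\phi$ does.
So $s_+$ and $\hat s_+$ collide and $\| \hat s_+ - s_+ \| = \sigma_+$, as required.

\medskip
\noindent
{\bf C.}
Call a pair $(w, w') \in D \times D$ {\it matched} if $|w - a(t_0)| = |w' - a(t_1)|$ for all $a \in A$.
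Every polynomial split by $A$ then has the same norm at $(t_0, w)$ as at $(t_1, w')$.

Let $(w, w')$ and $(y, y')$ be matched, and assume that
$$
f(w) \in W
\quad \mbox{or} \quad
|f(w) - y| = |g(w') - y'|.
$$
Let $Y$ and $Y'$ be balls of the same radius centered at $w$ and $w'$, both open or both closed.
We prove that {\it $f = y$ has as many solutions in $Y$ as $g = y'$ has in $Y'$}, counted with multiplicity.
It is enough to consider closed balls.
We use that the number of roots of a polynomial in a ball around $0$ is determined by the norms of its coefficients.

For a root $a \in A$ of $Q$, we have $a(t_0) \in Y$ if and only if $a(t_1) \in Y'$.
If this happens for some root, take these points as centers.
The solutions $a(t_0) + u$ of $f = y$ are given by the roots of
$$
\sum_{j = 0}^d \left( P_j(t_0, a(t_0)) - y Q_j(t_0, a(t_0)) \right) u^j.
$$
By (C2), the coefficients have the same norms as those for $t_1$ and $y'$.

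Suppose now that the balls contain no pole.
Since $A$ splits $P$ and $Q$, we have $|f(w)| = |g(w')|$.
So $|f(w) - y| = |g(w') - y'|$ also when $f(w) \in W$.
By~\eqref{difference}, the solutions $w + u \in Y$ of $f = y$ are given by the roots of
$$
(f(w) - y) Q(t_0, w) Q(t_0, w + u) + \sum_{j = 1}^d H_j(t_0, w) u^j.
$$
On $Y$ we have $|Q(t_0, w + u) - Q(t_0, w)| < |Q(t_0, w)|$.
So the number of these roots does not change if $Q(t_0, w + u)$ is replaced by $Q(t_0, w)$.
After this replacement the coefficients have the same norms as those for $t_1$, $w'$ and $y'$.

\medskip
\noindent
{\bf D.}
Enumerate $E$ as $x_0 = b, x_1, x_2, \ldots$, so that $f(x_k)$ comes before $x_k$ for $k \ge 1$.
We define $h(x_k) \in E'$ by induction.
We require that $g(h(x_k)) = h(f(x_k))$ for $k \ge 1$, and that
\begin{equation}\label{distances}
|h(x_k) - w'| = |x_k - w|
\end{equation}
for every pair $(w, w')$ in
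$$
\cF_k = \{ (s(t_0), s(t_1)) \mid s \in S \} \cup \{ (x_i, h(x_i)) \mid i < k \}.
$$
By part~A we can take $h(b) = b$.

Let $k \ge 1$, and put $x = x_k$, $y = f(x)$ and $y' = h(y)$.
By induction $|y - w| = |y' - w'|$ for all $(w, w') \in \cF_k$.
In particular $(y, y')$ is matched, since an element $a \in A$ with values in $W$ is at the constant distance $|a|$ from every point of $D$.
Note also that for $(w, w') \in \cF_k$, either $f(w) \in W$ or $(f(w), g(w')) \in \cF_k$.

The point $x$ escapes, so it is in no collision ball.
Therefore any two pairs $(w, w')$ and $(v, v')$ of $\cF_k$ satisfy
\begin{equation}\label{alternative}
|w - v| = |w' - v'|
\quad \mbox{or} \quad
\max \{ |w - v|, |w' - v'| \} < |x - w|.
\end{equation}
If $x = w$ for some $(w, w') \in \cF_k$, put $h(x) = w'$.
Then~\eqref{distances} follows from~\eqref{alternative}, and $|g(w') - y'| = |f(w) - y| = 0$.
From now on we assume that there is no such pair.

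For every $(w, w') \in \cF_k$, part~C applies to the open and the closed balls of radius $|x - w|$ around $w$ and $w'$.
This is clear if the pair is matched.
If it is not, then by~\eqref{alternative} there is $a \in A \cap S$ such that $a(t_0)$ and $a(t_1)$ are also centers of these balls.
That pair belongs to $\cF_k$, and it is matched by (C1).

As $g^{-1}(y')$ is finite, it suffices to find, for each finite non-empty set $\cG \subset \cF_k$, a point of $g^{-1}(y')$ satisfying~\eqref{distances} for the pairs in $\cG$.
Choose $(v, v') \in \cG$ minimizing $r = |x - v|$, and put $Y = B(v, r)$ and $Y' = B(v', r)$.

If $(w, w') \in \cG$ and $|x - w| > r$, then $|w - v| = |x - w|$.
So $|w' - v'| = |x - w|$ by~\eqref{alternative}, and every point of $Y'$ is at the required distance from $w'$.

For the remaining pairs we have $|x - w| = r$.
By~\eqref{alternative} they satisfy $w' \in Y'$, and two of them give the same ball $B^-(w, r)$ exactly when they give the same ball $B^-(w', r)$.
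We thus obtain pairwise disjoint open balls $Y_1, \ldots, Y_m \subset Y$, and corresponding pairwise disjoint open balls $Y_1', \ldots, Y_m' \subset Y'$.
By part~C, the equation $g = y'$ has as many solutions in $Y' \setminus \bigcup_i Y_i'$ as $f = y$ has in $Y \setminus \bigcup_i Y_i$.
The latter set contains the solution $x$.
So the former contains a solution, which is at distance exactly $r$ from each remaining $w'$.
This completes the induction.

By Lemma~\ref{extension}, the map $h$ induces a $J$-equivalence.
Since $0 \in A$, it preserves $|x|$ as well as $|x - y|$ on $J(f)$.
So it preserves the chordal distance.
\qed

\section{Active critical points.}
To find Misiurewicz bifurcations we first need a repelling cycle in $\pp$, which a $p$-adic rational map may lack.
When $J(f)$ is non-empty, such a cycle is provided by~\cite{FR2} for $p > d$ and by~\cite{FNW} for maps with algebraic coefficients.
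We have none of these hypotheses, and we deduce its existence from activity.

Put $f = R_{t_0}$ and take a trap with $\varrho$ large.
There is $\varrho_1 \in [1, \varrho)$ such that
\begin{equation}\label{collar}
|z| > \varrho_1
\ \mbox{ implies } \
|f(z)| \ge |z|,
\mbox{ and also } |f'(z)| \le 1 \mbox{ if } f(z) \in D.
\end{equation}
Indeed, if $\infty$ is indifferent then $|f(z)| = |z|$ and $|f'(z)| = 1$ for large $|z|$.
If it is attracting and $\varrho_1$ is close to $\varrho$, then $|z| > \varrho_1$ implies $f(z) \in W$.

Let $K_n = f^{-n}(D)$, a decreasing sequence of sets, and let
$$
\Phi_n = \sup \{ |(f^n)'(z)| \mid z \in K_n \}.
$$
As $K_1$ is at positive distance from the poles, there is $\eta \in (0, 1)$, less than this distance, such that for $z \in K_1$ and $|u| \le \eta$,
\begin{equation}\label{Taylor}
|f'(z)| \le \eta^{-1}
\quad \mbox{and} \quad
|f(z + u) - f(z) - f'(z) u| \le \eta^{-1} |u|^2.
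\end{equation}

\subsection{Perturbed orbits.}\label{perturbed}
Bounds on derivatives control the propagation of errors.

\begin{lem}
Let $M \ge \max \{ \Phi_0, \ldots, \Phi_n \}$, $r = \eta M^{-2}$ and $x \in K_n$.
If $|z_0 - x| \le r$ and $|z_{k + 1} - f(z_k)| \le r$ for $k < n$, then $|z_k - f^k(x)| \le Mr$ for $k \le n$.
In particular $z_k \in D$.
\end{lem}

\begin{proof}
Put $x_k = f^k(x)$ and $u_k = z_k - x_k$.
Define $e_0 = u_0$ and $e_{k + 1} = u_{k + 1} - f'(x_k) u_k$.
If $|u_k| \le Mr$, then $|e_{k + 1}| \le r$ by~\eqref{Taylor}.
Since $u_k = \sum_{i \le k} (f^{k - i})'(x_i) e_i$, the assertion follows by induction.
\end{proof}

The lemma has two consequences.
First, {\it if the sequence $\Phi_n$ is bounded, then every marked point $a$ is passive at $t_0$}.
Indeed, if $a(t_0)$ does not escape and $t$ is near $t_0$, the lemma applies inductively to the orbit of $a(t)$ under $R_t$.
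So $a(t)$ does not escape, and we use Lemma~\ref{traps}.

Second, $B(x, \eta M^{-2}) \subset K_n$.
As $|(f^n)'| \le M$ on this ball, its points satisfy
\begin{equation}\label{Lipschitz}
|(f^n)'(z) - (f^n)'(x)| \le \eta^{-1} M^3 |z - x|.
\end{equation}

\subsection{Repelling cycles.}\label{repelling}
We now treat the case of unbounded derivatives.

\begin{prop}
If the sequence $\Phi_n$ is unbounded, then $f$ has a repelling cycle in $\pp$.
\end{prop}

We use the following fact, see~\cite{BR}, Chapter~8.
Let $\phi$ be a continuous subharmonic function on an open Berkovich ball, and let $\nu \ge 0$ be its Riesz measure.
Then $\phi(\zeta(y, r))$ is a non-decreasing convex function of $\log r$, with right derivative $\nu(\sB(y, r))$.

\begin{proof}
Suppose there is no repelling cycle.
Put $C = \log (1/\eta) / \log (\varrho/\varrho_1)$ and fix an integer $N > 10 C$.
For $1 \le m \le N$, each fixed point of $f^m$ in $D$ is the center of a ball contained in $D$ that $f^m$ maps into itself.
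Let $U$ be the union of these finitely many balls.
No point of $U$ escapes, so the derivatives of the iterates of $f$ are uniformly bounded on $U$.
Fix $\varepsilon \in (0, 1)$ such that $z \in U$ whenever $z \in D$ and $|f^m(z) - z| \le \varepsilon$ for some $1 \le m \le N$.

There are arbitrarily large $n$ such that $\Phi_{n + 1} > M := \max \{ \Phi_0, \ldots, \Phi_n \}$.
We take one for which $n$ and $M$ are large in terms of the constants above.
Choose $x \in K_{n + 1}$ with $|(f^{n + 1})'(x)| > M$, and put $F = f^n$ and $x_k = f^k(x)$.
Then $|F'(x)| \ge \eta M$ and $|f'(x_n)| > 1$.
By~\eqref{collar} we have $|x_k| \le \varrho_1$ for all $k \le n$.

\smallskip
\noindent
$\bullet$
Put $\sV = \sB(x, \varrho M^{-1/2})$.
Define $\psi = \log^+ (M^{-1/2} |F'|)$ on $\sV$ and $\psi = 0$ elsewhere.
Let $\theta$ be a rational function with $|\theta| \le \varepsilon$ on $\sV$.
Then $|\theta'| < M^{1/2}$ on $\sV$, so $G = F - \theta$ is not constant.
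For $\zeta \in \sB^-(0, \varrho)$ put
$$
\phi_\theta(\zeta) = \max \{ \psi(\xi) \mid G(\xi) = \zeta \}.
$$

On $\sV$ the conditions $|G| < \varrho$ and $|F| < \varrho$ are equivalent, so $0 \le \phi_\theta \le \frac12 \log M$.
If the boundary point of $\sV$ satisfies them, then $\psi$ vanishes near that point by~\eqref{Cauchy}.
Hence $\psi$ is continuous and subharmonic on $\{ |G| < \varrho \}$.
The function $\phi_\theta$ is continuous because $G$ is open and proper.
It is subharmonic: if $u$ is harmonic on an affinoid and $\phi_\theta \le u$ on its boundary, then $\psi \le u \circ G$ on the preimage of the affinoid, by the maximum principle.
Moreover $\phi_\theta(\zeta) = \phi_0(\zeta)$ when $\diam(\zeta) > \varepsilon$, since such a point has the same preimages in $\sV$ under $F$ and under $G$.

Let $\nu$ be the Riesz measure of $\phi_0$.
We have
$$
\phi_0(\zeta(0, \varrho_1)) \ge \phi_0(x_n) \ge \tfrac12 \log M + \log \eta.
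$$
Comparing with the upper bound gives $\nu(\sB(0, \varrho_1)) \le C$.
Therefore, for $k \le N$,
\begin{equation}\label{lower}
\phi_0(\zeta(x_k, \varepsilon)) \ge \tfrac12 \log M + \log \eta - C \log (\varrho_1/\varepsilon).
\end{equation}

\smallskip
\noindent
$\bullet$
Fix $0 \le k \le N$ and take $\theta = f^k - x_k$.
For large $M$ we have $|\theta| \le \varepsilon$ on $\sV$, by~\eqref{Taylor}.
We claim that $\phi_\theta(\zeta(x_k, M^{-3})) = 0$.

Otherwise there is $\xi \in \sV$ with $G(\xi) = \zeta(x_k, M^{-3})$ and $|G'|(\xi) = |F'|(\xi) > M^{1/2}$.
By~\eqref{Cauchy} applied to $G - x_k$, the ball $Y$ defining $\xi$ has radius less than $M^{-3}$.
It meets $K_n$, because $|F|(\xi) < \varrho$.
So it is contained in $K_n$, and~\eqref{Lipschitz} shows that $|F'| > M^{1/2}$ at every point of $Y$.
As $G$ has no pole in $Y$, it maps $Y$ onto $B(x_k, M^{-3})$.
So there is $z \in Y$ with $G(z) = x_k$, that is, $f^n(z) = f^k(z)$.
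The fixed point $f^k(z)$ of $f^{n - k}$ has multiplier $F'(z)/\theta'(z)$, so it is repelling.
This contradiction proves the claim.

\smallskip
\noindent
$\bullet$
By the claim,~\eqref{lower} and convexity, the right derivative of $\phi_\theta(\zeta(x_k, r))$ with respect to $\log r$ at $r = \varepsilon$ is at least $1/10$ for large $M$.
This derivative equals $\nu(\sB(x_k, \varepsilon))$.
Since $N > 10 C$, these $N + 1$ balls are not pairwise disjoint.
So $|x_i - x_j| \le \varepsilon$ for some $i < j \le N$, and $x_i \in U$.
Then $|F'(x)|$ is bounded independently of $M$, which contradicts $|F'(x)| \ge \eta M$.
\end{proof}

\subsection*{Proof of Theorem~B}
{\bf 1.}
Let $c$ be active at $t_0$.
By Sections~\ref{perturbed} and~\ref{repelling}, $f$ has a repelling cycle.
By B\'ezivin's theorem~\cite{Bz}, the repelling periodic points are then dense in the infinite set $J(f)$.
So there is a repelling cycle of period at least~$2$ that meets no critical orbit of $f$.
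Let $O_t$ be its continuation over a small ball $T$ around $t_0$, on which it remains repelling.
The rest of the argument is modeled on the complex case~\cite{Mc2}.

After a base change $t = t_0 + s^m$, which is a local isomorphism away from $t_0$, all the critical points are marked.
Denote the distinct ones by $c_1, \ldots, c_l$.
Write $c_i \to c_j$ if $R_t^k(c_i(t)) \equiv c_j(t)$ for some $k \ge 1$, and choose $k_0 \ge 2$ such that one can always take $k \le k_0$.
Shrink $T$ so that a relation $R_t^k(c_i(t)) = c_j(t)$ with $0 \le k \le k_0$ holds at a parameter $t \ne t_0$ only if it holds identically.
In particular the local degree at $c_i(t)$ is the same for all $t \ne t_0$.

Holomorphic functions on a ball that omit $0$ and $\infty$ form an equicontinuous family~\cite{Hs}.
Sending two points of $O_t$ to $0$ and $\infty$, we find parameters $t_1$ arbitrarily close to $t_0$ for which $c(t_1)$ lands on $O_{t_1}$.
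By the choice of the cycle, $t_1 \ne t_0$.

Let $c_j(t_1)$ be the last critical point in the orbit of $c(t_1)$.
Consider $c_j$ together with all $c_i$ such that $c_i \to c_j$.
None of them is periodic at $t_1$, so $\to$ is a strict order on them.
Let $c_i$ be one having no predecessor.
We check that it has a Misiurewicz bifurcation at $t_1$.

Condition (M1) is clear, and (M3) holds because $c_i(t_0)$ does not land on $O_{t_0}$.
The orbit of $c_i(t_1)$ meets critical points only in its first $k_0$ steps.
So all these encounters persist, and (M4) holds.
Finally, no critical point lands on $c_i(t_1)$ in one or two steps, so this point has $d^2 > 2d - 2$ distinct second preimages.
Their backward orbits are pairwise disjoint, as $c_i(t_1)$ is not periodic.
One of them contains no critical point, and this gives (M2).

Suppose that $t_0$ is stable.
Then $c(t_1)$ corresponds to a preperiodic critical point of $f$.
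So it satisfies one of finitely many relations $R_{t_1}^n(c(t_1)) = R_{t_1}^{n'}(c(t_1))$, with $n < n'$.
One of these holds for parameters accumulating at $t_0$, hence identically.
This contradicts the activity of $c$.

\smallskip
\noindent
{\bf 2.}
Activity is a closed condition, and it holds at Misiurewicz bifurcations (Section~\ref{Misiurewicz}).
In view of part~1, it remains to show that $t_0$ is stable when all the critical points are passive there.
Here the classical argument with holomorphic motions applies, compare with~\cite{Si}.

By Lemma~\ref{traps}, the critical points satisfy (C3) on a small closed ball $T$ around $t_0$.
As in part~A of Section~\ref{proof of A}, after shrinking $T$ there is $b \in D$ such that, for all $t \in T$, we have $R_t(b) \in W$ and $b$ lies in no critical orbit.

Let $y : T \to D$ be a holomorphic solution of $R_t^n(y(t)) = b$.
The curve $R_t(z) = y(t)$ is a finite \'etale cover of $T$ of degree $d$.
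Its monodromy group has order dividing $d!$, which is prime to $p$.
Such a cover of a ball is trivial (\cite{Ber}, Section~6.3).
By induction, all the iterated preimages of $b$ are holomorphic functions on $T$.
No two of them meet, so their differences are steady.
Thus $y(t_0) \mapsto y(t)$ satisfies the hypotheses of Lemma~\ref{extension}.
\qed

\section{Proof of Theorem~C.}
As in Benedetto's wandering domains~\cite{Be2}, we use an orbit that alternates long contracting and expanding stretches.
It is the orbit of a small ball on which the map is ramified, and which is steered by the parameter while the critical points escape.

Put $q = p(p + 1)$ and let $\omega$ be a primitive root of unity of order $q - 1$.
Choose $\Lambda \in \C_p$ whose norm $\kappa$ satisfies $1 < \kappa < |p|^{-1/2}$, and put
$$
r_0 = \kappa^{-1/(q - 1)}, \quad r_1 = \kappa^{-1/q}, \quad \sigma = r_0 r_1^{1/p}.
$$
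Then $|p| \kappa < \kappa^{-1} < r_0 < r_1 < 1$.
For $|t| \le r_1$ consider
$$
R_t(z) = \Lambda z^q (z - 1)^q (z - \omega) + tz.
$$
This map is $\kappa$-Lipschitz on $\cO_p$, and the points outside $\cO_p$ escape to infinity.
The preimage of $\cO_p$ is the union of
$$
B_0 = B(0, r_1), \quad B_1 = B(1, r_1), \quad B_\omega = B(\omega, \kappa^{-1}),
$$
which are mapped onto $\cO_p$ with degrees $q$, $q$ and $1$.
On $B_\omega$ we have $|R_t'| = \kappa$.
We write $x \approx y$ when $|x - y| < |y|$.

\subsection{Dynamics in $B_0$.}\label{runs}
The ball $B(0, r_0)$ is invariant.
Let $r_0 < |z| \le r_1$.
Then $R_t(z) \approx - \omega \Lambda z^q$, which has norm greater than $|z|$.
Since $p$ divides $q$ but not $\binom{q}{p}$, the Taylor coefficients $a_j$ of $R_t$ at $z$ satisfy
$$
|a_1| \le \max \{ \kappa |z|^q, r_1 \} \le 1,
\qquad
|a_j| \le |p| \kappa \ \mbox{ for } 1 < j < p,
$$
$$
|a_p| = \kappa |z|^{q - p},
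\qquad
|a_j| \le \kappa |z|^{q - j} \ \mbox{ for } j \ge 2.
$$
As $|z|$ decreases to $r_0$, the resulting bound for $\max_{j \ge 1} |a_j| \sigma^{j - 1}$ tends to a limit less than~$1$.
Moreover, for $|z|$ near $r_0$ we have $|a_p| \sigma^{p - 1} > r_1 \ge |a_j| \sigma^{j - 1}$ for $1 \le j < p$.
So there are $r_2 \in (r_0, r_1)$ and $\gamma < 1$, independent of $t$, with the following property.
{\it If $r_0 < |z| \le r_2$, then on $B(z, \sigma)$ the map $R_t$ is $\gamma$-Lipschitz and has degree at least $p$.}

A {\it run} is a piece of orbit in $B_0$ whose next point is in $B_\omega$.
Along a run the norms exceed $r_0$ and increase strictly, and the last one is $r_1$.
All but the last $m_0$ of them are at most $r_2$, for a constant $m_0$.

\subsection{The parameters.}
Consider the polynomials $s_n(t) = R_t^n(t) = R_t^{n + 1}(1)$.
If $s_n$ maps a closed ball contained in $B_0$ onto $B_0$ or $B_\omega$, then $s_{n + 1} = R_0(s_n) + t s_n$ maps it onto $\cO_p$, because $|t s_n| \le r_1$.
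Moreover, a polynomial that maps a closed ball over $B_0$ or $B_\omega$ maps a closed sub-ball onto it.

Start with $T_0 = B_0$ and $n_0 = 0$.
Given integers $m_k > m_0$, put $n_k = n_{k - 1} + m_k + k$.
We obtain closed balls $T_k \subset T_{k - 1}$ with $s_{n_k}(T_k) = \cO_p$ and the following property.
For $t \in T_k$, the points $s_n(t)$ with $n_{k - 1} \le n < n_k$ form a run of length $m_k$, followed by $k$ points of $B_\omega$.

We choose each $m_k$ in turn so large that, for $t \in T_k$,
\begin{equation}\label{cascade}
R_t^{n_k}(B(t, \sigma)) \subset B(s_{n_k}(t), \sigma/\kappa)
\quad \mbox{and} \quad
|s_{n_k}'(t)| = r_1 \kappa^k.
\end{equation}
The inclusion holds by induction if $\gamma^{m_k - m_0} \kappa^{m_0 + k + 1} \le 1$.
For the equality we use
$$
s_{n + 1}' = R_t'(s_n) s_n' + s_n.
$$
Let $n$ be the index of the last point of the run.
For large $m_k$,
$$
|s_n'| \le \max \{ \gamma^{m_k - m_0} \sup\nolimits_{T_{k - 1}} |s_{n_{k - 1}}'|, \ |s_{n - 1}| \} < r_1 = |s_n|.
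$$
So $|s_{n + 1}'| = r_1$.
As $\kappa r_1 > 1$, each of the next $k$ steps multiplies this norm by $\kappa$.

By~\eqref{cascade} the diameter of $T_k$ is at most $r_1^{-1} \kappa^{-k}$.
So these balls shrink to a parameter $t_*$.
Choose $t_k \in T_k$ with $s_{n_k}(t_k) = 1$.
Our family is $R_t$, for $t \in T_1$.

\subsection{The critical points.}
Let $t \in T_1$, so that $r_0 < |t| \le r_2$.
The coefficients of $R_t'$ differ from those of $\Lambda z^q (z - 1)^q + t$ by at most $|p| \kappa$.
So each finite critical point $z$ lies in $\cO_p$ and satisfies $\Lambda z^q (z - 1)^q \approx - t$.
Hence its image $v$ satisfies $v \approx \omega t$.

Since $\omega^q = \omega$, it follows that $R_t^n(v) \approx \omega s_n(t)$ for $n \le m_1$.
Thus $R_t^{m_1}(v) \approx \omega^2$.
This point is outside $B_0 \cup B_1 \cup B_\omega$, so it escapes to infinity.

\subsection{The bifurcation.}
Consider the following invariant of topological conjugacy.
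\begin{quote}
$(*)$ Some periodic point of $\sJ(R_t)$ is not fixed and has at most $p + 3$ preimages.
\end{quote}
Recall that $\sJ(R_t)$ is the boundary of the filled Julia set.
So a closed ball defines a point of $\sJ(R_t)$ exactly when it is a maximal ball of the filled Julia set.

Let $t = t_k$.
The point $t$ is periodic and its orbit visits $B_1$.
By~\eqref{cascade}, the ball $B(t, \sigma)$ is mapped into itself by $R_t^{n_k + 1}$.
So the maximal ball containing it defines a periodic point of $\sJ(R_t)$ that is not fixed.
We count its preimages.
There is one in $B_\omega$.
There is one in $B_1$, since $R_t$ maps $B(1, (|t|/\kappa)^{1/(q - 1)})$ with degree $q$ into $B(t, \sigma)$.
Each preimage $z$ of $t$ in $B_0$ satisfies $r_0 < |z| \le r_2$, so $B(z, \sigma)$ is mapped into $B(t, \sigma)$ with degree at least $p$.
Hence there are at most $q/p = p + 1$ preimages in $B_0$, and $(*)$ holds.

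Now let $t = t_*$.
On a closed ball of radius at most $r_1$ centered at $0$ or $1$, the rescaled reduction of $R_t$ has the form $\alpha u^q + \beta u$.
At a point $u \ne 0$ this polynomial has local degree $1$ or $p$.
So a point of $\sJ(R_t)$ with local degree greater than $p$ is defined by a ball centered at $0$ or $1$.

Suppose that $\zeta \in \sJ(R_t)$ has at most $p + 3$ preimages.
Since $2q + 1 > p(p + 3)$, one of them has local degree greater than $p$.
So the ball defining $\zeta$ contains $0$ or $t_*$.
In the first case $\zeta$ is fixed.
In the second it is not periodic, because the itinerary of $t_*$ through $B_0$ and $B_\omega$ is not periodic.
Thus $(*)$ fails at $t_*$.
\qed

\section{Proof of Theorem~D.}
By Section~\ref{Misiurewicz} and Theorem~B, in a family without Misiurewicz bifurcations {\it a marked critical point that lands on a repelling cycle at one parameter does so identically}.
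We pass freely to finite covers of the parameter space in order to mark critical and preperiodic points.
This does not affect the harmonicity of $L$.

\subsection{Families of dimension at least two.}
Apart from the flexible Latt\`es maps, which form curves in moduli space, the multipliers determine a conjugacy class up to finitely many choices~\cite{Mc1}.
This result and Thurston's rigidity theorem apply here, as $\C_p$ and $\C$ are isomorphic fields.
So some marked periodic point $w$ has a non-constant multiplier $\lambda$.

For all but finitely many $\lambda_0$, the level set $\{ \lambda = \lambda_0 \}$ has an image of positive dimension in moduli space.
Choose such a value with $|\lambda_0| > 1$.
We obtain a non-trivial family over a smooth affine curve $Y$, along which $w$ is everywhere repelling.
Suppose it has no Misiurewicz bifurcation.
We then argue as in~\cite{Mc1}.

After taking a cover of $Y$ and removing finitely many points, we can normalize three iterated preimages of $w$ to be $0$, $1$ and $\infty$.
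Let $c$ be a marked critical point that is not identically preperiodic.
Its iterates are pairwise distinct morphisms from $Y$ to $\mathbb P^1 \setminus \{ 0, 1, \infty \}$.
By the theorem of de Franchis, only finitely many such morphisms are non-constant.
So all the maps of the family agree at infinitely many points, and the family is trivial, a contradiction.

Hence every critical point is identically preperiodic.
By Thurston's rigidity theorem~\cite{DH}, the family consists of flexible Latt\`es maps.
Their multipliers are integers, which contradicts $|\lambda_0| > 1$.

\subsection{Curves.}
Zariski locally, lift the family to a pair $F$ of homogeneous polynomials, and a critical point $c$ to a nowhere vanishing vector $C$.
Put $C_n = F^n(C)$ and denote by $|C_n|$ the maximum of the norms of its coordinates.
The escape rate $G_c = \lim d^{-n} \log |C_n|$ is continuous and subharmonic on the Berkovich curve, and
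\begin{equation}\label{escape}
\log |C_n| = d^n G_c + O(1)
\end{equation}
locally uniformly.
By DeMarco's formula (\cite{De}; see~\cite{GOV} for non-Archimedean fields), $L$ differs by a harmonic function from $\sum_c G_c$, where the critical points are counted with multiplicity.
So $L$ is harmonic on an open set if and only if every $G_c$ is.

Suppose that $c$ has a Misiurewicz bifurcation at $t_1$, so that $t_1 \in \sX_{\rm rep}$.
If $G_c$ were harmonic near $t_1$, it would be constant on a ball around $t_1$.
By~\eqref{escape} we could multiply each $C_n$ by a constant so that $|C_n|$ is bounded above and below on this ball, uniformly in $n$.
The iterates of $c$ would then be uniformly Lipschitz there, which contradicts activity.

Conversely, suppose there is no Misiurewicz bifurcation.
After passing to a cover, a given point of $\sX_{\rm rep}$ has a neighborhood $U$ on which a marked periodic point $w$ is repelling.
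Replacing $F$ by an iterate, which does not change $G_c$, we assume that $w$ is fixed.
If $c$ is identically preperiodic, then $G_c$ is a multiple of the logarithm of the norm of a unit, so it is harmonic.
Otherwise the orbit of $c$ avoids $w$ throughout $U$.
Then, for a lift $V$ of $w$, the functions
$$
v_n = \frac{\log |C_n \wedge V| - \log |C_{n - 1} \wedge V|}{d^n - d^{n - 1}}
$$
are harmonic on $U$.
Let $e_n \ge 0$ be minus the logarithm of the chordal distance from $R^n(c)$ to $w$.
By~\eqref{escape},
$$
v_n = G_c - \frac{e_n - e_{n - 1} + O(1)}{d^n - d^{n - 1}}.
$$

Fix a set $\Sigma$ of $N$ points of $U$.
At each of them the increments $e_n - e_{n - 1}$ are bounded from below, because a rational map is Lipschitz.
If an increment exceeds a large enough constant, then $R^n(c)$ is so close to the repelling point $w$ that the next $N$ increments are negative.
So among any $N + 1$ consecutive values of $n$, there is one for which the increment exceeds this constant at no point of $\Sigma$.
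Hence $v_n \to G_c$ on $\Sigma$ along a subsequence.

Take for $\Sigma$ the finite boundary of an affinoid in $U$, together with any one of its points.
It follows that $G_c$ agrees on the affinoid with the harmonic extension of its boundary values.
Thus every $G_c$, and hence $L$, is harmonic on $\sX_{\rm rep}$.
\qed

\end{document}
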